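\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\SSp}{\mathcal{S}_p}
\newcommand{\GammaL}{\Gamma\mathrm{L}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The average centralizer in finite groups]{A restriction on the average centralizer\\ in finite groups}
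\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The average order of a centralizer in a finite group $G$ is the number $k(G)$ of its conjugacy classes, and Brauer's Problem 3 asks how large $G$ can be when this average is given.
We prove that $k(G)\ge c\log|G|/\log\log|G|$ for every finite group of order at least $4$, where $c>0$ is an absolute constant.
In the general bound of Baumeister, Mar\'oti and Tong-Viet, the denominator was $(\log\log|G|)^{3+\varepsilon}$.
We also locate the source of the remaining factor: the conjectured bound $k(G)\ge c\log|G|$ holds for every group that avoids two explicit kinds of chief factors.
\end{abstract}

\maketitle

\section{Introduction}

A finite non-abelian group cannot be large if the centralizers of all its non-central elements are small.
Fern\'andez-Alcober, Legarreta, Tortora and Tota \cite{fltt} take this as their starting point, and show that much of it survives if only the indices $|C_G(g):\langle g\rangle|$ are bounded.
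Another way of weakening the hypothesis is to ask that centralizers be small \emph{on average\/}.
The average in question is the number of conjugacy classes of $G$:
\[
k(G)=\frac{1}{|G|}\sum_{g\in G}|C_G(g)|.
\]
For instance, if $G$ is non-abelian and $|C_G(g)|\le m$ for all non-central $g$, then $k(G)\le 2m$.

Landau \cite{lan} proved in 1903 that $|G|$ is bounded in terms of $k(G)$.
His argument gives a lower bound for $k(G)$ of the order of $\log\log|G|$ (see \cite{erd-tur}), and Problem 3 in Brauer's list \cite{bra} asks for a substantially better one.
The problem is now usually understood as asking whether
\begin{equation}
\label{brauer}
k(G)\ge c\log|G|
\end{equation}
for an absolute constant $c>0$.
This holds for supersoluble groups \cite{cart}, and for nilpotent groups Jaikin-Zapirain \cite{jai} has a superlogarithmic bound.
For arbitrary groups, the results known to us have the form
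\[
k(G)\ge c\,\frac{\log|G|}{(\log\log|G|)^{\alpha}}.
\]
Pyber \cite{pyb} obtained $\alpha=8$.
Keller \cite{kel} lowered this to $7$, and to $1$ for soluble groups.
Baumeister, Mar\'oti and Tong-Viet \cite{bmt} reached $\alpha=3+\varepsilon$.
In this paper we prove the bound with $\alpha=1$ for all finite groups, and we prove (\ref{brauer}) itself for the groups that avoid two kinds of chief factors.
We do not settle (\ref{brauer}) in full.

As in \cite{pyb}, we count the classes contributed by each factor of a chief series.
The difficult factors are the abelian ones, so we start with linear groups.
Let $V\ne 0$ be a finite vector space over $\F_p$, and let $A\le\GL(V)$.
We write $\rho(A,V)$ for the number of orbits of $A$ on the set
\[
\{(g,v)\mid g \text{ a $p'$-element of } A,\ 0\ne v\in V,\ vg=v\},
\]
where $A$ acts by conjugation on the first coordinate.
A chief factor $V$ on which $G$ induces the group $A$ contributes at least $\rho(A,V)$ classes, and we would like this number to be comparable to $\log|V|$.
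Let $\SSp$ be the family of the simple groups $\PSL_2(q)$, ${}^2B_2(q)$ and ${}^2G_2(q)$ with $q$ a power of $p$.

\begin{thmA}
There is an absolute constant $C$ such that every irreducible subgroup $A$ of $\GL(V)$ satisfies one of the following:
\begin{enumerate}
\item
$\log|V|\le C\rho(A,V)$.
\item
$A$ is a subgroup of the semilinear group $\GammaL_1(|V|)$.
\item
$A$ has a composition factor in $\SSp$, defined over $\F_q$ say, and $\log|V|\le C\rho(A,V)\log q$.
\end{enumerate}
\end{thmA}

Theorem A is close in spirit to Hering's classification of transitive linear groups \cite{her}, and it too depends on the classification of finite simple groups.
Counting classes through stabilizers of vectors is familiar from work on the $k(GV)$-problem.
Here it replaces the bounds for $|A|$ in terms of $k(G)$ on which the earlier estimates rest.

We call a chief factor $V$ of $G$ \emph{bad\/} if it is an abelian $p$-group, $G$ has fewer than $\log|V|$ orbits on its non-trivial elements, and $G/C_G(V)$ is either contained in $\GammaL_1(|V|)$ or has a composition factor in $\SSp$.
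Let $q(G)$ be the order of the largest field that arises in this way, with $q(G)=2$ if there are no bad factors (see Definition \ref{bad}).

\begin{thmB}
There is an absolute constant $C$ with the following property.
In a chief series of a finite group $G$, the product of the orders of the factors that are not bad is at most $2^{Ck(G)}$.
Moreover,
\[
\log|G|\le C\,k(G)\log q(G).
\]
\end{thmB}

The parameter $q(G)$ is bounded by a power of $k(G)$, and also by a power of the largest order of an element.
This gives our main result.

\begin{thmC}
There is an absolute constant $c>0$ such that the following hold for every finite group $G$ of order at least $4$:
\begin{enumerate}
\item
If $G$ has no bad chief factors, then $k(G)\ge c\log|G|$.
\item
If the elements of $G$ have order at most $e$, then $k(G)\ge c\log|G|/\log e$.
\item
In all cases,
\[
k(G)\ge c\,\frac{\log|G|}{\log\log|G|}.
\]
\end{enumerate}
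\end{thmC}

\noindent
\textit{Notation.\/}
All groups are finite, and logarithms are to base $2$.
The letters $c$ and $C$ denote positive absolute constants, not necessarily the same at each occurrence, and the constants implied by $O(\,\cdot\,)$ are also absolute.
In particular, none of them depends on $p$.
We write $o(g)$ for the order of $g$, $C_e$ for the cyclic group of order $e$, and $\varphi$ for Euler's function.
For the standard properties of components and of the generalized Fitting subgroup, see \cite[Section 31]{asc}.

\section{The case of irreducible linear groups}

The aim of this section is to prove Theorem A.
Throughout, $V$ is a non-zero finite vector space over $\F_p$, and $A\le\GL(V)$.
The number of orbits of $A$ on non-zero vectors is at most $\rho(A,V)$, as we see from the pairs $(1,v)$.

\vspace{7pt}

The proof plays two elementary facts against each other.
The first is that, when $\rho(A,V)$ is small, a $p'$-element with a fixed vector must have small order.

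\begin{lem}
\label{small order}
Suppose that $n=\log|V|\ge 2$ and $\rho(A,V)\le n$.
If a $p'$-element $g\in A$ fixes a non-zero vector, then $\log o(g)\le 3\log^2 n$.
\end{lem}

\begin{proof}
All powers of $g$ fix the same non-zero vector, so $\langle g\rangle$ meets at most $n$ conjugacy classes of $A$.
Hence $o(g)$ has at most $n$ divisors, and therefore at most $\log n$ prime divisors.

Let $h\in\langle g\rangle$ have prime power order $a$.
Then $h$ has an eigenvalue $\zeta$ of order $a$ in $\overline{\F}_p$.
If $h^j$ lies in a given class of $A$, then $\zeta^j$ is an eigenvalue of the elements of that class.
So each class contains at most $\dim V\le n$ powers of $h$.
It follows that $\varphi(a)\le n^2$, and $a\le 2n^2$.
Consequently $o(g)\le(2n^2)^{\log n}$, which gives the result.
\end{proof}

The second fact produces elements with fixed vectors.
It is Burnside's argument for Frobenius complements.

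\begin{lem}
\label{burnside}
If $D\cong C_e\times C_e$ acts linearly on $V$, then some element of order $e$ in $D$ fixes a non-zero vector.
\end{lem}

\begin{proof}
Let $K$ be the kernel of $D$ on an irreducible submodule.
Then $D/K$ is cyclic, so $K\not\le D^r$ for every prime $r$ dividing $e$.
Thus $K$ contains an element whose order is divisible by the full $r$-part of $e$.
Since $K$ is abelian, it has an element of order $e$.
\end{proof}

Next we collect what we need about simple groups.
Every simple group $T$ is generated by two elements, so $|\Aut T|\le|T|^2$.
Suppose that $T$ is of Lie type, of untwisted rank $\ell$ over $\F_q$.
We use the convention in which the twisted groups are $\PSU_{\ell+1}(q)$, ${}^2B_2(q)$, and so on.
Let $\widehat T$ be the corresponding simply connected group.
\begin{enumerate}
\item[(S1)]
With finitely many exceptions, $\widehat T$ is the universal cover of $T$.
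We have $\log|T|=O(\ell^2\log q)$, $|Z(\widehat T)|=O(\ell)$ and $|\Out T|=O(\ell\log q)$ \cite[Section 5.1]{kle-lie}.
\item[(S2)]
The group $\widehat T$ has at least $q^{\ell/2}$ conjugacy classes, by Steinberg's count of the semisimple ones \cite[Theorem 3.7.6]{car}.
\item[(S3)]
A non-trivial projective representation of $T$ in a characteristic not dividing $q$ has degree at least $q^{c\ell}$ \cite{lan-sei}.
\item[(S4)]
If $T\in\SSp$, then $|T|\le q^7$, and $T$ has an element of order at least $(q-1)/2$.
\end{enumerate}

\begin{lem}
\label{tori}
Apart from finitely many simple groups $T$, the following hold for every prime $p$:
\begin{enumerate}
\item
If $T=\Alt(s)$, then both $T$ and its universal cover contain $C_e\times C_e$ for some $e$ prime to $p$ with $\log e\ge c\sqrt s$.
\item
If $T$ is of Lie type in characteristic $p$ and $T\notin\SSp$, then $\widehat T$ contains $C_e\times C_e$ for some $e$ prime to $p$ with $\log e\ge c\,\ell\log q$.
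\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $e$ be the product of the odd primes up to $\sqrt s$ other than $p$.
For large $s$, Chebyshev's estimates show that $\log e\ge c\sqrt s$ and that these primes add up to at most $s/2$.
So $T$ contains two elements of order $e$ with disjoint supports.
They generate a subgroup of odd order, which lifts to the double cover.

(ii) Suppose first that $\ell\le 20$.
If $T$ is unitary, then a maximal torus of $\widehat T$ contains $C_{q+1}\times C_{q+1}$.
Otherwise the twisted rank of $T$ is at least $2$, and a maximally split torus contains $C_{q-1}\times C_{q-1}$.

If $\ell>20$, then $T$ is classical, and a Levi subgroup of $\widehat T$ contains $\SL_j(q)$ with $j=\lfloor\ell/2\rfloor$.
This in turn contains $\GL_i(q)\times\GL_i(q)$ with $i=\lfloor(j-1)/2\rfloor$.
Using Singer cycles, we can take $e=q^i-1$.
\end{proof}

We also need the following description of primitive linear groups.
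Estimates of this kind are well known (see for example \cite{gss}).
We prove the version that we use.

\begin{lem}
\label{primitive}
Let $H\le\GL(W)$ be irreducible and primitive over $\F_p$, with $w=\log|W|\ge 2$.
Let $Z$ be maximal among the abelian normal subgroups of $H$, and put $H_0=C_H(Z)$.
Let $E_1,\ldots,E_t$ be the components of $H_0$, and $T_i=E_i/Z(E_i)$.
Then:
\begin{enumerate}
\item
$Z$ spans a field $\F$ in $\End(W)$, and $|H:H_0|\le w$.
\item
$2^t\le w$, and for every $i$ there is a non-trivial irreducible $\F_pE_i$-module $U_i$ with $w\ge 2^{t-1}\log|U_i|$.
\item
If $d=\dim_{\F}W$ and $L$ is a normal subgroup of $H$, then
\[
\log|L|\le\frac wd+2\sum_{E_i\le L}\log|T_i|+O(\log^2w).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By Clifford's theorem, every normal subgroup of $H$ acts homogeneously on $W$.
So $Z$ spans a field $\F$, and $H/H_0$ embeds in $\Aut\F$.
This proves (i), and shows that $Z$ is cyclic of order less than $2^{w/d}$.

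The group $E=E_1\cdots E_t$ is normal in $H$, so it acts faithfully on an irreducible $\F_pE$-submodule of $W$.
The absolutely irreducible constituents of this submodule are Galois conjugate, so $E$ is faithful on each of them.
Such a constituent is a tensor product $M_1\otimes\cdots\otimes M_t$, where $M_i$ is an absolutely irreducible module for $E_i$ of dimension at least $2$.
Thus $2^t\le w$, and $M_i$ occurs at least $2^{t-1}$ times in $W\otimes\overline{\F}_p$.
Let $U_i$ be the irreducible $\F_pE_i$-module that has $M_i$ as a constituent.
Since Schur indices over finite fields are $1$, it contains $M_i$ only once.
Hence $U_i$ occurs at least $2^{t-1}$ times in $W$, and (ii) follows.

Let $F$ be the Fitting subgroup of $H_0$.
By the choice of $Z$, every abelian normal subgroup of $H$ that lies in $H_0$ is contained in $Z$.
Therefore $Z(F)=Z$.
Also $F$ has class at most $2$, since otherwise the penultimate non-trivial term of its lower central series would be abelian and non-central.
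Each $x\in F$ is then an eigenvector for the conjugation action of $F$ on $\End_{\F}(W)$, with character $y\mapsto[x,y]\in\F^\times$.
Different cosets of $Z$ give different characters, so $|F:Z|\le d^2\le w^2$.
Consequently the number of automorphisms of $F$ that centralize $Z$ is at most
\[
|\Aut(F/Z)|\,|\Hom(F/Z,Z)|\le(w^2)^{2\log w}\cdot w^2.
\]

Now put $L_0=L\cap H_0$.
A component of $H_0$ that is not contained in $L_0$ centralizes $L_0$.
Moreover $C_{H_0}(FE)=Z$, because $FE$ is the generalized Fitting subgroup of $H_0$.
So $L_0/(L_0\cap Z)$ is faithfully represented by its actions on $F$ and on the product of the components contained in $L$.
The latter product has at most $t!\prod_{E_i\le L}|T_i|^2$ automorphisms.
Since $t\le\log w$ and $|L:L_0|\le w$, we get (iii).
\end{proof}

We now have everything that is needed for Theorem A, which we prove in the following form.

\begin{thm}
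\label{linear}
Suppose that $A$ is irreducible, that $n=\log|V|$ is larger than a suitable absolute constant, and that $\rho(A,V)\le n$.
Then either $A\le\GammaL_1(|V|)$, or $A$ has a composition factor in $\SSp$, defined over $\F_q$, such that $n\le 420\,\rho(A,V)\log q$.
\end{thm}

Since $\rho(A,V)\ge1$, part (i) of Theorem A covers the cases that this statement leaves out.

\begin{proof}
Choose a decomposition $V=W_1\oplus\cdots\oplus W_m$ whose summands are permuted by $A$, with $m$ as large as possible.
Let $H$ be the group induced on $W=W_1$ by the stabilizer of this summand.
Then $H$ is irreducible and primitive.
Put $w=\log|W|$, so that $n=mw$.
Let $S$ be the transitive permutation group induced by $A$ on the summands, and let $B$ be the kernel of this action.

The support of a vector is the set of summands in which it has a non-zero component.
By considering supports, we see that $S$ has at most $\rho(A,V)$ orbits on the non-empty subsets of $\{1,\ldots,m\}$.
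In particular,
\begin{equation}
\label{m le rho}
m\le\rho(A,V).
\end{equation}

We first show that $m\le w^3$.
Suppose otherwise.
Then $w<m^{1/3}$ and $n<m^{4/3}$, so $m$ is large, and $S$ has fewer than $m^{4/3}$ orbits on non-empty subsets.
(Permutation groups with few orbits on subsets are studied in \cite{bab-pyb}; a crude argument is enough here.)

Assume that $S$ preserves a partition into $b\ge2$ blocks of size $a\ge2$.
The multiset of the sizes of the intersections of a subset with the blocks is invariant under $S$, and it takes $\binom{a+b}{b}$ values.
This number is at least $m^2/8$ if $\min\{a,b\}=2$, and at least $\max\{a,b\}^3/6\ge m^{3/2}/6$ otherwise.
In both cases it is too large, so $S$ is primitive.
A primitive group of degree $m$ that does not contain $\Alt(m)$ has order less than $50m^{\sqrt m}$ \cite{mar}, and so has exponentially many orbits on subsets.
Hence $S\ge\Alt(m)$.

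By Lemma \ref{tori}(i), $A$ now has a $p'$-element $g$ with $\log o(g)\ge c\sqrt m$.
The orbit of a non-zero vector of $W$ lies in $W_1\cup\cdots\cup W_m$, so it has length at most $m2^w$.
Therefore some power of $g$, of order at least $o(g)/(m2^w)$, fixes that vector.
Lemma \ref{small order} gives
\[
c\sqrt m\le w+\log m+3\log^2n,
\]
which is impossible for large $m$.

Thus $m\le w^3$ and $n\le w^4$, and in particular $w$ is large.
A $p'$-element of $H$ lifts to a $p'$-element of the stabilizer of $W$.
So Lemma \ref{small order} yields
\begin{equation}
\label{order bound}
\log o(g)\le 48\log^2w
\end{equation}
for every $p'$-element $g$, of $A$ or of $H$, that fixes a non-zero vector of $W$.

Since $A$ has at most $n$ orbits on non-zero vectors, we have $|A|\ge 2^n/(2n)$.
Also $|A:B|\le m^m$, and hence
\begin{equation}
\label{size B}
\log|B|\ge n-\log(2n)-m\log m\ge m(w-8\log w).
\end{equation}
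Let $L$ be the normal subgroup of $H$ induced by $B$.
The groups induced by $B$ on the other summands are isomorphic to $L$, so $|B|\le|L|^m$ and
\begin{equation}
\label{size L}
\log|L|\ge w-8\log w.
\end{equation}
We apply Lemma \ref{primitive} to $H$, and keep its notation.

Assume first that $d=1$.
Then $H\le\GammaL_1(|W|)$, and it is enough to show that $m=1$.
On each summand, $B$ induces a group with a cyclic $p'$-subgroup of index at most $w$.
Let $N$ consist of the elements of $B$ that act on every summand as elements of these cyclic subgroups.
Then $N$ is a $p'$-group, and $\log|N|\ge m(w-9\log w)$ by (\ref{size B}).
If $m\ge2$, it follows that
\[
\log|C_N(W)|\ge(m-1)w-9m\log w\ge(m-1)(w-18\log w).
\]
So on one of the other summands, $C_N(W)$ induces a cyclic group of order at least $2^{w-18\log w}$.
This contradicts (\ref{order bound}).

Assume now that $d\ge2$.
By (\ref{size L}) and Lemma \ref{primitive}(iii),
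\begin{equation}
\label{components are large}
\sum_{E_i\le L}\log|T_i|\ge\frac w5.
\end{equation}
We claim that $\log|T_i|=O(\log^5w)$ whenever $T_i\notin\SSp$.
For this we may ignore finitely many simple groups, among them the sporadic ones.

If $T_i$ is of Lie type in a characteristic other than $p$, then $q^{c\ell}\le\dim W\le w$ by (S3).
So $\ell\log q=O(\log w)$, and the claim follows from (S1).

In the remaining cases, let the universal cover of $T_i$ act on $W$ through $E_i$, and take the subgroup $C_e\times C_e$ provided by Lemma \ref{tori}.
By Lemma \ref{burnside}, some element of order $e$ fixes a non-zero vector of $W$.
Its image in $H$ has order at least $e/z$, where $z$ is the order of the centre of the cover.
Thus $\log e\le48\log^2w+\log z$, by (\ref{order bound}).
If $T_i=\Alt(s)$, this gives $s=O(\log^4w)$, and so $\log|T_i|\le s\log s=O(\log^5w)$.
If $T_i$ is of Lie type in characteristic $p$, then $z=O(\ell)$, so $\ell\log q=O(\log^2w)$ and $\log|T_i|=O(\log^4w)$.
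The claim is proved.

Since $t\le\log w$, the components with $T_i\notin\SSp$ contribute only $O(\log^6w)$ to (\ref{components are large}).
The other components of $L$ therefore contribute at least $w/6$.
Among these, let $E_1$ be one for which the field $\F_q$ is largest.
Then (S4) gives
\begin{equation}
\label{w and q}
w\le42\,t\log q,
\end{equation}
and in particular $q$ is large.
Every element of $\GL(U_1)$ has order less than $|U_1|$, so $|U_1|\ge(q-1)/2\ge\sqrt q$, again by (S4).
By Lemma \ref{primitive}(ii),
\[
2^{t-2}\log q\le w\le42\,t\log q,
\]
which forces $t\le10$.
Now (\ref{m le rho}) and (\ref{w and q}) show that $n=mw\le420\,\rho(A,V)\log q$.
Finally, $T_1$ is a composition factor of $L$, which is a quotient of the normal subgroup $B$ of $A$.
So $T_1$ is a composition factor of $A$.
\end{proof}

Neither of the last two alternatives in Theorem A can be removed.

\begin{exa}
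\label{transitive}
The group $\F_q^\times$ is transitive on the non-zero elements of $\F_q$, with trivial stabilizers.
The group $\SL_2(q)$ is transitive on the non-zero vectors of $\F_q^2$, and the stabilizers are $p$-groups.
In both cases $\rho(A,V)=1$, while $\log|V|$ equals $\log q$ and $2\log q$ respectively.
The second example also shows that the factor $\log q$ in (iii) is needed.
\end{exa}

\section{The general case}

We turn to an arbitrary finite group $G$, and estimate how many classes are lost on factoring out a minimal normal subgroup.
In the abelian case the answer involves the invariant of the previous section.

\begin{pro}
\label{abelian factor}
Let $N$ be a minimal normal subgroup of $G$ which is a $p$-group, and let $A=G/C_G(N)$.
Then $k(G)\ge k(G/N)+\rho(A,N)$.
\end{pro}

\begin{proof}
Let $X$ be the set of products $gv$, where $g$ is a $p'$-element of $G$ and $1\ne v\in C_N(g)$.
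Every element of $G/N$ has a preimage outside $X$.
Indeed, a $p'$-element has a preimage which is a $p'$-element, and the other elements have no preimage in $X$.
Hence at least $k(G/N)$ classes of $G$ are disjoint from $X$.

The elements $g$ and $v$ are the $p'$-part and the $p$-part of $gv$.
So the classes contained in $X$ correspond to the orbits of $G$ on the pairs $(g,v)$.
Since every $p'$-element of $A$ lifts to a $p'$-element of $G$, there are at least $\rho(A,N)$ such orbits.
\end{proof}

The non-abelian case is easier, and the argument is the usual one (compare \cite{pyb,bmt}).

\begin{pro}
\label{non-abelian factor}
Let $N\cong T^m$ be a minimal normal subgroup of $G$, where $T$ is a non-abelian simple group.
Then $k(G)\ge k(G/N)+c\log|N|$.
If $T$ is of Lie type over $\F_q$, then also $k(G)\ge q^c$.
\end{pro}

\begin{proof}
Let $k^*(T)$ be the number of orbits of $\Aut T$ on $T$.
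For each non-trivial orbit and each $j\in\{1,\ldots,m\}$, choose an element of $N$ with $j$ coordinates in that orbit and the other coordinates trivial.
No two of these elements are conjugate in $G$, so
\[
k(G)\ge k(G/N)+m(k^*(T)-1).
\]
It suffices to show that $k^*(T)-1\ge c\log|T|$, and that $k^*(T)\ge q^c$ for groups of Lie type.
As $k^*(T)\ge2$, we may ignore finitely many groups.

For $T=\Alt(s)$, the products of disjoint cycles of lengths $3$, $5$ and $7$ give at least $cs^3$ cycle types, while $\log|T|\le s\log s$.
For $T$ of Lie type, (S1) and (S2) give
\[
k^*(T)\ge\frac{k(\widehat T)}{|Z(\widehat T)|\,|\Out T|}\ge q^{\ell/3}
\]
with finitely many exceptions, while $\log|T|=O(\ell^2\log q)=O(q^{\ell/3})$.
\end{proof}

So only the exceptions in Theorem A can stand in the way of (\ref{brauer}).
We give them a name.

\begin{dfn}
\label{bad}
Let $V$ be a chief factor of $G$ which is a $p$-group, and put $A=G/C_G(V)$.
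Suppose that $A$ has fewer than $\log|V|$ orbits on the non-trivial elements of $V$.
\begin{enumerate}
\item
If $A\le\GammaL_1(|V|)$, we say that $V$ is \emph{bad of the first kind\/}, and put $q(V)=|V|$.
\item
If $A$ has a composition factor in $\SSp$, we say that $V$ is \emph{bad of the second kind\/}, and let $q(V)$ be the largest order of a field of definition of such a factor.
\end{enumerate}
We write $q(G)$ for the maximum of $2$ and of the numbers $q(V)$, as $V$ runs over the bad chief factors of $G$.
\end{dfn}

Theorem B is now obtained by adding up along a chief series.

\begin{thm}
\label{chief series}
Let $1=G_0<G_1<\cdots<G_h=G$ be a chief series of $G$, with factors $V_i=G_i/G_{i-1}$.
Then
\[
\sum_{V_i\ \mathrm{not\ bad}}\log|V_i|\le C\,k(G)
\qquad\text{and}\qquad
\log|G|\le C\,k(G)\log q(G).
\]
\end{thm}

\begin{proof}
Put $\delta_i=k(G/G_{i-1})-k(G/G_i)$, so that $\delta_1+\cdots+\delta_h=k(G)-1$.
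It is enough to prove that $\log|V_i|\le C\delta_i$ if $V_i$ is not bad, and that $\log|V_i|\le C\delta_i\log q(G)$ if it is.

For non-abelian $V_i$, this is Proposition \ref{non-abelian factor} applied to $G/G_{i-1}$.
Let $V_i$ be abelian, and put $A=G/C_G(V_i)$.
Then $\delta_i\ge\rho(A,V_i)$ by Proposition \ref{abelian factor}.
If $A$ has at least $\log|V_i|$ orbits on non-trivial elements, then $\delta_i\ge\log|V_i|$.
Otherwise we apply Theorem A.
In case (i) we have $\log|V_i|\le C\delta_i$.
In cases (ii) and (iii) the factor $V_i$ is bad, and $\log|V_i|\le C\delta_i\log q(V_i)$.
\end{proof}

It remains to control the size of the fields.

\begin{lem}
\label{fields}
Let $G$ be a non-trivial group, and let $e$ be the largest order of an element of $G$.
Then $\log q(G)=O(\log k(G))$ and $\log q(G)=O(\log e)$.
\end{lem}

\begin{proof}
Both $k(G)$ and $e$ are at least $2$, so we may assume that $q(G)=q(V)$ for a bad factor $V$.
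Put $A=G/C_G(V)$.

Suppose that $V$ is of the first kind, and let $n=\log|V|$.
Then $|A|\ge(2^n-1)/n$.
The scalars in $A$ form a cyclic normal subgroup $A_0$ of index at most $n$, and so
\begin{equation}
\label{scalars}
e\ge|A_0|\ge\frac{2^n-1}{n^2}.
\end{equation}
Every element of $A_0$ has at most $n$ conjugates in $A$.
Hence $k(G)\ge k(A)\ge(2^n-1)/n^3$, and both assertions follow.

If $V$ is of the second kind, then $G$ has a composition factor in $\SSp$ defined over the field of order $q=q(V)$.
So $e\ge(q-1)/2$ by (S4).
Applying Proposition \ref{non-abelian factor} to a suitable quotient of $G$, we also get $k(G)\ge q^c$.
\end{proof}

Parts (i) and (ii) of Theorem C are immediate from Theorem \ref{chief series} and Lemma \ref{fields}.
The same two results show that
\[
\log|G|\le C\,k(G)\log k(G).
\]
If $k(G)\ge\log|G|$, then part (iii) is clear.
Otherwise $\log k(G)\le\log\log|G|$, and (iii) follows from the displayed inequality.
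This completes the proof of Theorem C.

\begin{rmk}
By Theorem B, the bound (\ref{brauer}) holds in any class of groups in which $q(G)$ is bounded.
The rational groups, in which every element is conjugate to all generators of the cyclic subgroup it generates, form such a class.
Indeed, quotients of rational groups are rational.
So for a bad factor of the first kind we get $\varphi(|A_0|)\le n$ in the notation above, and then (\ref{scalars}) bounds $n$.
For the second kind we use the theorem of Feit and Seitz \cite{fei-sei}, by which a non-abelian composition factor of a rational group is alternating or one of five groups of Lie type.
\end{rmk}

\vspace{7pt}

Can the last factor $\log\log|G|$ be removed from Theorem C?
By Theorem B, if $k(G)/\log|G|$ tends to zero along a sequence of groups, then the bad chief factors account for all but a vanishing proportion of $\log|G|$.
The simplest situation that our results leave open is that of a semidirect product $G=P\rtimes\F_q^\times$, where $P$ is a $p$-group, $q$ is a power of $p$, and $\F_q^\times$ acts as in Example \ref{transitive} on most of the chief factors in $P$.
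Each of these factors adds $\log q$ to $\log|G|$, but Proposition \ref{abelian factor} credits it with only one class.
Any further classes have to come from $p$-elements of $G$, and hence from the commutator structure of $P$.
For a $p$-group without operators, a gain of this nature is the content of Jaikin-Zapirain's theorem \cite{jai}.
We do not know whether, in the presence of $\F_q^\times$, the gain always reaches the required factor $\log q$.

\end{document}
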